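\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Cs}{\mathrm C^*}
\newcommand{\Cr}{\mathrm C^*_{\mathrm r}}
\newcommand{\Uone}{\mathrm U(1)}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}

\title[Cartan Subalgebras with Circle Spectrum]{Uniqueness of Cartan Subalgebras with Circle Spectrum in Irrational Rotation Algebras}
\author{Claude}
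\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any two Cartan subalgebras of an irrational rotation algebra whose spectra are circles are conjugate by an automorphism. Thus an infinite-dimensional classifiable $\Cs$-algebra can have a Cartan subalgebra that is determined by its spectrum alone. We also classify the Cartan subalgebras of irrational rotation algebras whose spectrum contains an open arc, show that the Jiang--Su algebra and the UHF algebras have no such Cartan subalgebras, and give examples with $K_1$-groups $\Z$ and $\Z^4$ in which uniqueness fails.
\end{abstract}

\maketitle

\section{Introduction}

By work of Kumjian \cite{Kum86} and Renault \cite{Ren08}, a Cartan subalgebra of a $\Cs$-algebra amounts to a presentation of that algebra by a twisted \'etale groupoid. Two Cartan subalgebras give isomorphic presentations exactly when they are \textit{conjugate}, meaning that an automorphism carries one onto the other. Call a $\Cs$-algebra \textit{classifiable} if it is simple, separable, nuclear, and $\mathcal Z$-stable and satisfies the UCT. Every such algebra has a Cartan subalgebra \cite{Li20}, so one would like to know when a particular one can be singled out.

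Some restriction is needed. Li and Renault \cite[Proposition~5.1]{LR19} used Cartan subalgebras of the Jiang--Su algebra $\mathcal Z$ to produce, within a single algebra, Cartan subalgebras whose spectra have arbitrarily large dimension. In view of this, X.~Li \cite[Section~1]{Li22} raised the problem of fixing the homeomorphism type of the spectrum and looking for a unique Cartan subalgebra with that spectrum. The basic form of this problem is the following.

\begin{quest}\label{q:main}
Is there an infinite-dimensional unital classifiable $\Cs$-algebra that has, for some compact space $X$, exactly one conjugacy class of Cartan subalgebras with spectrum $X$?
\end{quest}

Earlier results point toward a negative answer. Blackadar \cite{Bla90} found uncountably many conjugacy classes in the CAR algebra with spectrum the product of a circle and a Cantor space. Unital UCT Kirchberg algebras have infinitely many classes with Cantor spectrum \cite{LR19}, and Kopsacheilis and Winter \cite{KW25} showed that the CAR algebra does as well. Every unital stably finite classifiable algebra with torsion-free $K_0$ and trivial $K_1$ has continuum many classes with spectrum the Menger curve \cite{Li22}. Classification or rigidity theorems for Cartan subalgebras are available for dimension drop algebras \cite{BR21}, uniform Roe algebras \cite{WW20}, and the Toeplitz algebra \cite{KS26}, none of which is simple. We know of no earlier positive instance of Question~\ref{q:main}.

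Let $\T=\R/\Z$, let $\theta$ be irrational, and let $A_\theta=C(\T)\rtimes_\theta\Z$ be the irrational rotation algebra. An \textit{open arc} in a space is an open subset homeomorphic to $\R$. Our main result answers Question~\ref{q:main} affirmatively.

\begin{thmx}[see Theorem~\ref{thm:classification}]\label{thm:A}
Every Cartan subalgebra of $A_\theta$ with spectrum homeomorphic to $\T$ is conjugate to the canonical copy of $C(\T)$.

More generally, if the spectrum of a Cartan subalgebra of $A_\theta$ contains an open arc, then it is a finite disjoint union of circles. Listing the traces of the minimal projections gives a bijection from the conjugacy classes of these Cartan subalgebras onto the finite multisets of positive elements of $\Z+\theta\Z$ with sum one.
\end{thmx}

Nothing is assumed here about the groupoid, its isotropy, or its twist. The examples with several circles go back to Kumjian; see \cite[Section~5]{LR19}. What is new is that there are no others. Theorem~\ref{thm:A} also gives a classification under a finer equivalence relation.

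\begin{corx}[see Corollary~\ref{cor:approx-inner}]\label{cor:B}
Up to approximately inner automorphisms, the Cartan subalgebras of $A_\theta$ with spectrum $\T$ are parametrized by the coset space
\[
\mathrm{GL}_2(\Z)\Big/\left\{\pm\begin{pmatrix}1&n\\0&1\end{pmatrix}:n\in\Z\right\}.
\]
\end{corx}

The proof of Theorem~\ref{thm:A} rests on a dichotomy that holds in any simple algebra with a trace and requires neither nuclearity nor the UCT.

\begin{thmx}[see Theorem~\ref{thm:dichotomy}]\label{thm:C}
Let $A$ be a unital simple separable $\Cs$-algebra with a tracial state $\tau$, and let $B\subseteq A$ be a Cartan subalgebra whose spectrum contains an open arc. Then this spectrum is a finite disjoint union of circles, and $A$ has nonzero projections of arbitrarily small trace. Moreover, one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item the Weyl groupoid of $B$ is an increasing union of open subgroupoids with finite orbits, and $K_1(A)$ is cyclic;
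\item the Weyl groupoid of $B$ is induced by a group of isometries of $\R$ whose translation subgroup has rank at least two and is contained in $\tau(K_0(A))$.
\end{enumerate}
\end{thmx}

To prove Theorem~\ref{thm:C}, we use the trace to measure arc length, which turns the Weyl groupoid into a groupoid of local isometries. Powers--Rieffel projections \cite{Rie81} realize its translation lengths as traces (Lemma~\ref{lem:projection}). If a relatively compact set of arrows generates an infinite orbit, then arbitrarily small translations are defined on one fixed interval, and conjugating by them shows that every arrow can be continued indefinitely (Proposition~\ref{prop:continuation}). This mechanism comes from the theory of pseudogroups of isometries developed by Levitt \cite{Lev93} and by Gaboriau, Levitt, and Paulin \cite{GLP94}; we prove the version that we need directly. If no such orbit exists, then cutting the circles at finitely many points leaves towers of intervals, and $K_1(A)$ is generated by the class of a single arc (Proposition~\ref{prop:locally-finite}).

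For $A_\theta$, the first alternative is ruled out by $K_1(A_\theta)\cong\Z^2$, and the range of the trace forces the translation subgroup to be isomorphic to $\Z^2$. In this rank every twist is trivial (Lemma~\ref{lem:twist}). A second use of $K$-theory then excludes reflections and identifies the translation subgroup, which gives Theorem~\ref{thm:A}.

Kumjian \cite{Kum88} constructed an AF algebra having a Cartan subalgebra with spectrum $\T$, and both $\mathcal Z$ and the UHF algebras have Cartan subalgebras with connected one-dimensional spectrum \cite{Li22}. Our analysis shows that in the latter algebras the spectrum can never be a circle, an interval, or any other graph.

\begin{corx}[see Corollary~\ref{cor:nonexistence}]\label{cor:D}
Neither $\mathcal Z$ nor any UHF algebra has a Cartan subalgebra whose spectrum contains an open arc.
\end{corx}

Finally, the uniqueness in Theorem~\ref{thm:A} is not a general feature of circle spectra. It can fail in each alternative of Theorem~\ref{thm:C}, even when the trace is unique.

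\begin{thmx}[see Propositions~\ref{prop:orbit-breaking} and~\ref{prop:three-torus}]\label{thm:E}
For $k=1$ and for $k=4$, there is a unital classifiable $\Cs$-algebra with a unique tracial state and $K_1\cong\Z^k$ that has continuum many pairwise nonconjugate Cartan subalgebras with spectrum $\T$.
\end{thmx}

These examples lead to a question that we leave open.

\begin{quest}
Suppose that a unital classifiable $\Cs$-algebra has exactly one conjugacy class of Cartan subalgebras with spectrum $\T$. Must it be a matrix algebra over an irrational rotation algebra?
\end{quest}

Section~\ref{sec:prelim} collects background on Cartan subalgebras and rotation algebras. In Section~\ref{sec:circles}, we study Weyl groupoids on circles and prove Theorem~\ref{thm:C} and Corollary~\ref{cor:D}. Section~\ref{sec:uniqueness} treats twists and contains the proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}. The examples for Theorem~\ref{thm:E} are constructed in Section~\ref{sec:examples}.

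\section{Preliminaries}\label{sec:prelim}

All $\Cs$-algebras in this paper are separable. A \textit{trace} is a tracial state unless stated otherwise, and we use the same letter for a trace and the homomorphism it induces on $K_0$. We write $\Uone$ for the group of complex numbers of modulus one.

\subsection{Cartan subalgebras and Weyl groupoids}

\begin{defi}[\cite{Ren08}]
Let $A$ be a unital $\Cs$-algebra. A maximal abelian $\Cs$-subalgebra $B\subseteq A$ is a \textit{Cartan subalgebra} if it is the range of a faithful conditional expectation and $A$ is generated by the elements $a$ with $aBa^*\cup a^*Ba\subseteq B$.
\end{defi}

An \'etale groupoid $G$ is \textit{effective} if each arrow is determined by the germ of the local homeomorphism it induces on the unit space, and \textit{principal} if all its isotropy groups are trivial. A \textit{twist} over $G$ is a locally trivial central extension $\Sigma\to G$ by $\Uone$. It is \textit{trivial} if it has a continuous multiplicative section.

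\begin{thm}[\cite{Kum86,Ren08}]\label{thm:renault}
Let $B\cong C(X)$ be a Cartan subalgebra of a unital $\Cs$-algebra $A$. Then there are a second countable Hausdorff effective \'etale groupoid $G$ with unit space $X$ and a twist $\Sigma$ over $G$ such that
\[
(A,B)\cong(\Cr(G,\Sigma),C(X)).
\]
The pair $(A,B)$ determines $(G,\Sigma)$ up to isomorphism, and every such $(G,\Sigma)$ defines a Cartan subalgebra.
\end{thm}

We call $G$ the \textit{Weyl groupoid} of $B$ and identify its arrows with germs of local homeomorphisms of $X$. Elements of $A$ are regarded as continuous sections of the line bundle over $G$ associated with $\Sigma$. We use the following standard facts; see \cite{Ren08,Sim20} and \cite[Section~4]{LR19}.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G:simple} The algebra $A$ is simple if and only if $G$ is minimal.
\item\label{G:trace} Every trace on $A$ restricts to a $G$-invariant probability measure on $X$. Every such measure, composed with the expectation, is a trace. If $G$ is principal, all traces have this form.
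\item\label{G:sub} If $H\subseteq G$ is an open subgroupoid, then $\Cr(H,\Sigma)\subseteq A$ by extension by zero. Increasing unions of open subgroupoids give inductive limits, and restrictions to clopen subsets of $X$ give corners.
\item\label{G:exact} If $H\subseteq G$ is an open subgroupoid containing $X$ and $S\subseteq X$ is finite and $H$-invariant, then there is an exact sequence
\[
0\to\Cr(H|_{X\setminus S},\Sigma)\to\Cr(H,\Sigma)\to\Cr(H|_S,\Sigma)\to0,
\]
provided that $H|_S$ is finite.
\end{enumerate}

\subsection{Rotation algebras and classification}

The algebra $A_\theta$ is generated by $u\in C(\T)$, $u(x)=e^{2\pi ix}$, and a unitary $v$ with $vgv^*=g(\,\cdot-\theta)$ for $g\in C(\T)$. Its \textit{flip} is the automorphism given by $u\mapsto u^*$ and $v\mapsto v^*$.

\begin{thm}\label{thm:rotation-facts}
Let $\theta$ be irrational.
\begin{enumerate}[label=(\roman*)]
\item The algebra $A_\theta$ is simple and has a unique trace, which maps $K_0(A_\theta)$ isomorphically onto $\Z+\theta\Z$. The group $K_1(A_\theta)$ is free abelian with basis $[u],[v]$ \cite{PV80,Rie81}.
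\item Projections in $A_\theta\otimes\mathcal K$ with the same $K_0$-class are Murray--von Neumann equivalent \cite{Rie83}.
\item The crossed product of $A_\theta$ by the flip is AF \cite{BK92}.
\item The action on $K_1$ defines a surjection $\Aut(A_\theta)\to\mathrm{GL}_2(\Z)$ whose kernel consists of the approximately inner automorphisms \cite{EE93,ER93}.
\end{enumerate}
\end{thm}

The classification theorem is needed only in Section~\ref{sec:examples}. It is the result of work by many authors; see \cite{CGSTW} for the form stated here and for its history.

\begin{thm}\label{thm:elliott}
Unital classifiable $\Cs$-algebras with a unique trace $\tau$ are classified up to isomorphism by $(K_0,[1],K_1,\tau\colon K_0\to\R)$.
\end{thm}

We end with an observation that will be used to compare Cartan subalgebras.

\begin{rem}\label{rem:isometry}
Let $C(\T)\subseteq A$ and $C(\T)\subseteq A'$ be Cartan subalgebras, and suppose that each of $A,A'$ has a unique trace, which restricts to Lebesgue measure. An isomorphism of these pairs acts on $C(\T)$ by $g\mapsto g\circ s$, where $s$ is a homeomorphism preserving Lebesgue measure. Hence $s(x)=\epsilon x+c$ with $\epsilon\in\{1,-1\}$. Conjugation by $s$ carries one Weyl groupoid onto the other.
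\end{rem}

\section{Weyl groupoids on circles}\label{sec:circles}

Throughout this section, $A$ is a unital simple $\Cs$-algebra with a trace $\tau$, and $B=C(X)$ is a Cartan subalgebra such that $X$ contains an open arc. Let $(G,\Sigma)$ be as in Theorem~\ref{thm:renault}, and let $\mu$ be the measure on $X$ defined by $\tau$.

\subsection{Local isometries and projections}

\begin{lemma}\label{lem:circles}
The space $X$ is a disjoint union of finitely many circles $X_1,\dots,X_k$. The measure $\mu$ has full support and no atoms. If arcs are given their $\mu$-length, every arrow of $G$ is the germ of a local isometry.
\end{lemma}

\begin{proof}
The union of all open arcs in $X$ is open, invariant, and nonempty. It equals $X$ by \ref{G:simple}, so $X$ is a compact one-manifold without boundary. The support of $\mu$ is closed and invariant, hence equal to $X$. Every orbit is dense and therefore infinite, so the invariant probability measure $\mu$ has no atoms. Thus each circle can be parametrized by $\mu$-length. The last assertion holds because a measure-preserving homeomorphism between intervals of $\R$ is an isometry.
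\end{proof}

Put $\ell_i=\mu(X_i)$, and choose locally isometric covering maps $p_i\colon\R\to X_i$. Write $T_c\in\Isom(\R)$ for translation by $c$, so that the deck group of $p_i$ is generated by $T_{\ell_i}$. For $\gamma\in\Isom(\R)$ and $t\in\R$, let $[j,\gamma,i;t]$ denote the germ at $p_i(t)$ of the map $p_i(s)\mapsto p_j(\gamma s)$, defined for $s$ near $t$. Every germ of a local isometry of $X$ has this form, and
\[
[m,\gamma',j;\gamma t]\,[j,\gamma,i;t]=[m,\gamma'\gamma,i;t].
\]
All coincidences between these symbols are generated by
\begin{equation}\label{eq:identifications}
[j,\gamma,i;t]=[j,T_{\ell_j}\gamma,i;t]=[j,\gamma T_{-\ell_i},i;t+\ell_i].
\end{equation}
Since $G$ is \'etale, the sets
\[
D_{ji}(\gamma)=\{t\in\R:[j,\gamma,i;t]\in G\}
\]
are open.

\begin{defi}\label{def:model}
Let $\ell=(\ell_1,\dots,\ell_k)$ be any tuple of positive numbers, and let $\Gamma\subseteq\Isom(\R)$ be a countable subgroup containing $T_{\ell_1},\dots,T_{\ell_k}$. The groupoid \textit{induced by $\Gamma$} on $\bigsqcup_i\R/\ell_i\Z$ is the groupoid of germs
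\[
G(\Gamma;\ell)=\{[j,\gamma,i;t]:1\le i,j\le k,\ \gamma\in\Gamma,\ t\in\R\}.
\]
The \textit{translation subgroup} of $\Gamma$ is $\Lambda=\{c\in\R:T_c\in\Gamma\}$. We also regard $\Lambda$ as a subgroup of $\Gamma$, of index at most two.
\end{defi}

The groupoid $G(\Gamma;\ell)$ is second countable, Hausdorff, effective, and \'etale. It is minimal when $\Lambda$ is dense in $\R$.

\begin{lemma}\label{lem:small}
Let $H\subseteq G$ be a subgroupoid with an infinite orbit. Then there are an index $i$, a convergent sequence $(t_n)$ in $\R$, and nonzero numbers $\varepsilon_n\to0$ such that $[i,T_{\varepsilon_n},i;t_n]\in H$ for all $n$.
\end{lemma}

\begin{proof}
By compactness, there are arrows $g_n=[i,\gamma_n,j;t]\in H$ with a common source such that the numbers $t_n=\gamma_nt$ are distinct and converge. After passing to a subsequence, all $\gamma_n$ have the same orientation. Then $g_{n+1}g_n^{-1}=[i,T_{\varepsilon_n},i;t_n]$ with $\varepsilon_n=t_{n+1}-t_n$.
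\end{proof}

The next lemma is the Powers--Rieffel construction \cite{Rie81}. It uses a single germ and is unaffected by the twist.

\begin{lemma}\label{lem:projection}
If $[i,T_\lambda,i;t]\in G$ and $0<\lambda<\ell_i$, then $A$ contains a projection $p$ with $\tau(p)=\lambda$.
\end{lemma}

\begin{proof}
Choose $0<\eta<\min\{\lambda,\ell_i-\lambda\}$ with $[t,t+\eta]\subseteq D_{ii}(T_\lambda)$. The closed arcs $I=p_i([t,t+\eta])$ and $I'=p_i([t+\lambda,t+\lambda+\eta])$ are disjoint. Let $f\in C(X)$ increase linearly from $0$ to $1$ on $I$, equal $1$ on $p_i([t+\eta,t+\lambda])$, decrease linearly to $0$ on $I'$, and vanish elsewhere.

A line bundle over an interval is trivial. Hence there is a continuous section $z\in A$, supported on the arrows $[i,T_\lambda,i;s]$ with $t\le s\le t+\eta$, whose squared modulus at such an arrow is $(f-f^2)(p_i(s))$. The values of $f$ at the source and the range of each of these arrows add up to one. Therefore
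\[
z^2=0,\qquad z^*z+zz^*=f-f^2,\qquad fz+zf=z,
\]
and $p=f+z+z^*$ is a projection. If $h\in C(X)$ equals $1$ on $I'$ and $0$ on $I$, then $\tau(z)=\tau(hz)=\tau(zh)=0$. Thus $\tau(p)=\int f\,d\mu=\lambda$.
\end{proof}

\subsection{Continuation of germs}

\begin{defi}
A \textit{band} in $G$ is a set $\{[j,\gamma,i;t]:t\in I\}$, where $I$ is a bounded open interval whose closure lies in $D_{ji}(\gamma)$. We say that $G$ is \textit{locally finite} if every subgroupoid generated by $X$ and finitely many bands has only finite orbits.
\end{defi}

Bands are open and cover $G$, so countably many of them cover $G$.

\begin{prop}\label{prop:continuation}
Suppose that $G$ is not locally finite. Then each set $D_{ji}(\gamma)$ is either empty or equal to $\R$. For a suitable choice of the maps $p_i$, we have $G=G(\Gamma;\ell)$, where the translation subgroup of $\Gamma$ has rank at least two.
\end{prop}

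\begin{proof}
Let $H$ be generated by $X$ and finitely many bands, and suppose that $H$ has an infinite orbit. For $\delta>0$, call an arrow $[j,\gamma,i;t]$ \textit{$\delta$-wide} if $(t-\delta,t+\delta)\subseteq D_{ji}(\gamma)$. This condition is compatible with \eqref{eq:identifications}. Since each $\gamma$ is an isometry, the $\delta$-wide arrows form a subgroupoid containing $X$. For sufficiently small $\delta$ it contains the generating bands, and hence all of $H$.

Apply Lemma~\ref{lem:small} to $H$, numbering the circles so that $i=1$. Let $J$ be the open interval of length $\delta$ centered at $\lim t_n$. The arrows $[1,T_{\varepsilon_n},1;t_n]$ and their inverses are $\delta$-wide. After discarding finitely many $n$, we therefore have $J\subseteq D_{11}(T_{\pm\varepsilon_n})$ for all $n$. Since $J$ is an interval, composing these arrows gives
\begin{equation}\label{eq:slide}
s\in D_{11}(T_c)\qquad\text{whenever } c\in\bigcup_n\varepsilon_n\Z\text{ and } s,\,s+c\in J.
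\end{equation}

We show that every $D_{ji}(\gamma)$ is closed. Let $t$ lie in its closure. By minimality, there are arrows $[1,\alpha,i;t]$ and $[1,\beta,j;\gamma t]$ in $G$ with $\alpha t\in J$ and $\beta\gamma t\in J$. Put $s=\alpha t$ and $\gamma'=\beta\gamma\alpha^{-1}$. As $D_{1i}(\alpha)$ and $D_{1j}(\beta)$ are open, $s$ lies in the closure of $D_{11}(\gamma')$. In particular, the open set
\[
D_{11}(\gamma')\cap J\cap(\gamma')^{-1}(J)
\]
is nonempty. Because $\varepsilon_n\to0$, it contains a point $s+c$ with $c\in\bigcup_n\varepsilon_n\Z$. Write $\gamma'(s+c)=\gamma's+c'$, where $c'=\pm c$. Then $\gamma'=T_{-c'}\gamma'T_c$, and
\[
[1,\gamma',1;s]=[1,T_{-c'},1;\gamma's+c']\,[1,\gamma',1;s+c]\,[1,T_c,1;s].
\]
The middle factor belongs to $G$ by the choice of $c$, and the outer factors belong to $G$ by \eqref{eq:slide}. Hence $s\in D_{11}(\gamma')$, and it follows that $t\in D_{ji}(\gamma)$. Being open and closed, $D_{ji}(\gamma)$ is empty or equal to $\R$.

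Set $\Gamma_{ji}=\{\gamma:D_{ji}(\gamma)=\R\}$. These sets are countable, are nonempty by minimality, and satisfy $\Gamma_{mj}\Gamma_{ji}\subseteq\Gamma_{mi}$ and $\Gamma_{ji}^{-1}=\Gamma_{ij}$. For each $i\ne1$, choose $\gamma_i\in\Gamma_{i1}$ and replace $p_i$ by $p_i\circ\gamma_i$. Then every $\Gamma_{i1}$ contains the identity, so every $\Gamma_{ji}$ equals the group $\Gamma=\Gamma_{11}$. Moreover, $T_{\ell_i}\in\Gamma_{ii}=\Gamma$. Thus $G=G(\Gamma;\ell)$.

Finally, each $T_{\varepsilon_n}$ belongs to the group generated by the $T_{\ell_i}$ and the finitely many isometries that defined the bands. The translation subgroup of that group is finitely generated. The numbers $\varepsilon_n$ therefore generate a finitely generated nondiscrete subgroup of $\R$, which must have rank at least two. Since $T_{\varepsilon_n}\in\Gamma$ for all $n$, the proof is complete.
\end{proof}

\subsection{Towers of intervals and \texorpdfstring{$K$}{K}-theory}

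\begin{prop}\label{prop:locally-finite}
Suppose that $G$ is locally finite. Then:
\begin{enumerate}[label=(\roman*)]
\item $A$ is an inductive limit of type~I algebras, and $K_0(A)$ is torsion-free;
\item the map $K_1(B)\to K_1(A)$ is surjective, and $K_1(A)$ is cyclic;
\item if $K_1(A)=0$, then there is a nonzero homomorphism $K_0(A)\to\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $G$ as an increasing union of open subgroupoids $H_n$, each generated by $X$ and finitely many bands. By \ref{G:sub}, $A$ is the inductive limit of the algebras $A_n=\Cr(H_n,\Sigma)$. Fix $n$ and put $H=H_n$.

Take one point from each circle, together with the points $p_i(t)$ and $p_j(\gamma t)$ for each endpoint $t$ of the interval defining a generating band. Let $S_0$ be the union of the $H$-orbits of these points. It is finite and invariant, and its complement is a finite union of open arcs. Away from $S_0$, each generating band maps entire components of $X\setminus S_0$ isometrically onto entire components. Hence $H|_{X\setminus S_0}$ consists of the germs of finitely many isometries between these components.

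Let $S$ be obtained from $S_0$ by adding the midpoints of all the components. Then $S$ is still invariant. An isometry between two of the resulting half-arcs that comes from $H$ must match their midpoint ends, so there is at most one for each pair of half-arcs. Thus $H|_{X\setminus S}$ is a finite disjoint union of towers, each the product of an open interval with the full equivalence relation on a finite set. The twist is trivial on each tower, as one sees by choosing lifts of the isometries from one level to all the others. There are at most two germs between any two points, so $H|_S$ is finite. By \ref{G:exact}, we obtain an extension
\begin{equation}\label{eq:extension}
0\to J_n\to A_n\to F_n\to0,\qquad J_n\cong\bigoplus_{r=1}^m C_0(0,1)\otimes M_{d_r},
\end{equation}
with $F_n$ finite-dimensional. Its six-term sequence is
\begin{equation}\label{eq:six-term}
0\to K_0(A_n)\to K_0(F_n)\xrightarrow{\ \partial\ }K_1(J_n)=\Z^m\to K_1(A_n)\to0.
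\end{equation}
This proves (i).

For a component $I$ of $X\setminus S$, let $u_I\in1+C_0(I)$ be a unitary that winds once. Its class in $K_1(J_n)$ is, up to sign, the basis vector of the tower containing $I$. These classes generate $K_1(A_n)$ by \eqref{eq:six-term}, so $K_1(B)\to K_1(A)$ is surjective. If $I\subseteq X_i$, then $u_I$ also represents a generator of the summand $K_1(C(X_i))$ of $K_1(B)$. By minimality, for any $i,j$ and all large $n$, some tower has levels in both $X_i$ and $X_j$. The generators of the summands therefore have the same image in $K_1(A)$ up to sign. This proves (ii).

For (iii), suppose first that $G$ is principal. Then $K_0(F_n)$ is generated by the characteristic functions $e_x$ of the points $x\in S$. Lift $e_x$ to a narrow tent function $f\in C(X)$. We get $\partial[e_x]=[e^{2\pi if}]=\pm[u_I]\pm[u_{I'}]$, where $I$ and $I'$ are the components adjacent to $x$. Thus every vector in the image of $\partial$ has even coordinate sum. By \eqref{eq:six-term}, a generator of $K_1(C(X_1))$ has nonzero image in every $K_1(A_n)$, so $K_1(A)\ne0$.

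Consequently, if $K_1(A)=0$, some point $x$ has nontrivial isotropy. At each point $y$ of its orbit $O$, the isotropy group is generated by the germ $r_y$ of the reflection about $y$. Choose a lift $\tilde r_x\in\Sigma$ of $r_x$ of order two. The isotropy group of $\Sigma$ at $x$ is abelian, so conjugation transports $\tilde r_x$ to a well-defined lift $\tilde r_y$ of each $r_y$. For $a\in A_n$, let $\varphi(a)$ be the sum over $y\in O$ of the coefficient of $a$ at $r_y$ with respect to $\tilde r_y$. Only points of $S$ contribute, so $\varphi$ factors through $F_n$. It is a tracial linear functional because the family $(\tilde r_y)$ is invariant under conjugation, and it is compatible with the inclusions $A_n\subseteq A_{n+1}$.

The group $K_0(F_n)$ is generated by the projections $e_y$ at points without isotropy in $H_n$, and by the two minimal subprojections of $e_y$ at points with isotropy. The value of $\varphi$ on each of these is $0$ or $\pm1/2$. Hence $2\varphi$ induces a homomorphism $K_0(A)\to\Z$.

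To see that it is nonzero, choose $n$ with $r_x\in H_n$ and put $e_\pm=(e_x\pm\tilde r_x)/2\in F_n$. Extend $\tilde r_x$ to a section $w$ of modulus one over the reflection of a short arc centered at $x$. The function $w^2$ is symmetric about $x$ and equals $1$ there. Dividing $w$ by the square root of $w^2$ that equals $1$ at $x$, we may assume that $w^2=1$. If $f$ is a symmetric tent function supported in this arc, then $f(1\pm w)/2$ lifts $e_\pm$. On the punctured arc, each of these lifts is $f$ times a constant rank-one projection in $M_2$. Therefore $\partial[e_+]=\partial[e_-]$. By \eqref{eq:six-term}, the class $[e_+]-[e_-]$ comes from $K_0(A_n)$, and $\varphi$ takes the value $1$ on it.
\end{proof}

\begin{thm}\label{thm:dichotomy}
The space $X$ is a finite disjoint union of circles, and $A$ has nonzero projections of arbitrarily small trace. Moreover, one of the following holds:
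\begin{enumerate}[label=(\roman*)]
\item $G$ is locally finite, and $K_1(A)$ is cyclic;
\item $G\cong G(\Gamma;\ell)$, where $\ell_i=\tau(1_{X_i})$ and the translation subgroup $\Lambda$ of $\Gamma$ has rank at least two and is contained in $\tau(K_0(A))$.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertions follow from Lemma~\ref{lem:circles}, Lemma~\ref{lem:small} with $H=G$, and Lemma~\ref{lem:projection}. If $G$ is locally finite, Proposition~\ref{prop:locally-finite} gives (i). Otherwise, Proposition~\ref{prop:continuation} applies. The group $\Lambda$ is then dense in $\R$, so it is generated by $\Lambda\cap(0,\ell_1)$. This set lies in $\tau(K_0(A))$ by Lemma~\ref{lem:projection}.
\end{proof}

\begin{cor}\label{cor:nonexistence}
Neither $\mathcal Z$ nor any UHF algebra has a Cartan subalgebra whose spectrum contains an open arc.
\end{cor}

\begin{proof}
The algebra $\mathcal Z$ has no projections other than $0$ and $1$. For a UHF algebra, the range of the trace on $K_0$ lies in $\mathbb Q$, which excludes Theorem~\ref{thm:dichotomy}(ii). Its $K_1$-group vanishes, and its $K_0$-group is a noncyclic subgroup of $\mathbb Q$, which has no nonzero homomorphism to $\Z$. Proposition~\ref{prop:locally-finite}(iii) excludes the remaining case.
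\end{proof}

\section{Cartan subalgebras of irrational rotation algebras}\label{sec:uniqueness}

We now examine the second alternative of Theorem~\ref{thm:dichotomy} in rank two. In the next two lemmas, $\Gamma$ and $\ell$ are as in Definition~\ref{def:model}, and the translation subgroup of $\Gamma$ is
\[
\Lambda=\Z a\oplus\Z b,\qquad\text{where } a>0\text{ and }\vartheta=b/a\text{ is irrational}.
\]

\subsection{Twists in rank two}

We will use the following elementary fact. For $c>0$ and $f\in C(\R,\Uone)$, there is $h\in C(\R,\Uone)$ such that
\begin{equation}\label{eq:coboundary}
f(t)=h(t)h(t-c)^{-1},\qquad t\in\R.
\end{equation}
Indeed, choose $h$ continuously on $[0,c]$ with $h(c)=f(c)h(0)$, and use \eqref{eq:coboundary} to extend it in both directions.

\begin{lemma}\label{lem:twist}
Every twist $\Sigma$ over $G(\Gamma;\ell)$ is trivial.
\end{lemma}

\begin{proof}
Let $N$ be the set of pairs $(\gamma,\sigma)$, where $\gamma\in\Gamma$ and $\sigma\colon\R\to\Sigma$ is a continuous lift of $t\mapsto[1,\gamma,1;t]$. This is a group under
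\[
(\gamma,\sigma)(\gamma',\sigma')=\bigl(\gamma\gamma',\ t\mapsto\sigma(\gamma't)\sigma'(t)\bigr).
\]
Since circle bundles over $\R$ are trivial, there is an exact sequence
\begin{equation}\label{eq:group-extension}
1\to C(\R,\Uone)\to N\to\Gamma\to1.
\end{equation}
Conjugation by a lift of $\gamma$ acts on the kernel by $h\mapsto h\circ\gamma^{-1}$.

We first show that \eqref{eq:group-extension} splits. Fix a lift $U$ of $T_a$. By \eqref{eq:coboundary}, any two lifts of $T_a$ are conjugate under $C(\R,\Uone)$, and the same then holds for $T_{-a}$. Each $\gamma\in\Gamma$ conjugates $T_a$ to $T_{\pm a}$, so it has a lift that conjugates $U$ to $U^{\pm1}$. Hence the normalizer $N_1$ of $\langle U\rangle$ in $N$ maps onto $\Gamma$. Its kernel consists of the $a$-periodic functions, and we obtain an extension
\begin{equation}\label{eq:reduced-extension}
1\to C(\R/a\Z,\Uone)\to N_1/\langle U\rangle\to\Gamma/\langle T_a\rangle\to1.
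\end{equation}
If $\Gamma=\Lambda$, the quotient is infinite cyclic, and \eqref{eq:reduced-extension} splits.

Otherwise, the quotient is the free product of two groups of order two, generated by the images of two reflections. Let $\rho$ be one of these reflections, and let $W\in N_1$ be a lift of $\rho$. The function $W^2$ is $a$-periodic. It is also $\rho$-invariant, since it commutes with $W$. Thus it factors through the compact interval $\R/\langle T_a,\rho\rangle$, and so has an $a$-periodic $\rho$-invariant continuous square root $h$. Then $h^{-1}W\in N_1$ is a lift of $\rho$ of order two. Hence \eqref{eq:reduced-extension} splits in this case too.

In both cases, the preimage in $N_1$ of the image of a splitting maps isomorphically onto $\Gamma$. This gives a homomorphism $\gamma\mapsto(\gamma,\sigma_\gamma)$ from $\Gamma$ to $N$.

It remains to pass from $\R$ to the circles. For each $i$, choose a continuous lift $\kappa_i\colon\R\to\Sigma$ of $t\mapsto[i,\mathrm{id},1;t]$. The element
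\[
\kappa_i(t+\ell_i)\,\sigma_{T_{\ell_i}}(t)\,\kappa_i(t)^{-1}
\]
lies over a unit, and so defines a function in $C(\R,\Uone)$. Multiplying $\kappa_i$ by $h\in C(\R,\Uone)$ multiplies this function by $h(t+\ell_i)h(t)^{-1}$. By \eqref{eq:coboundary}, we may therefore arrange that
\begin{equation}\label{eq:deck}
\kappa_i(t+\ell_i)\,\sigma_{T_{\ell_i}}(t)=\kappa_i(t),\qquad t\in\R.
\end{equation}
Now consider the assignment
\[
[j,\gamma,i;t]\longmapsto\kappa_j(\gamma t)\,\sigma_\gamma(t)\,\kappa_i(t)^{-1}.
\]
By \eqref{eq:deck} and the identity $\sigma_{\gamma\gamma'}(t)=\sigma_\gamma(\gamma't)\sigma_{\gamma'}(t)$, it respects both relations in \eqref{eq:identifications}. It is a continuous multiplicative section of $\Sigma$.
\end{proof}

\subsection{The classification}

The next lemma identifies the untwisted algebras. The argument with corners in part (ii) is the one behind Kumjian's examples; compare \cite[Section~5]{LR19}.

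\begin{lemma}\label{lem:algebras}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma\ne\Lambda$, then $K_1(\Cr(G(\Gamma;\ell)))=0$.
\item If $\ell_1+\dots+\ell_k=na$ for an integer $n$, then $\Cr(G(\Lambda;\ell))\cong M_n(A_\vartheta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add one circle of length $a$, and put $D=\Cr(G(\Gamma;\ell_1,\dots,\ell_k,a))$. This algebra is simple by \ref{G:simple}. Let $q$ be the characteristic function of the added circle, and let $p=1-q$. Then $pDp=\Cr(G(\Gamma;\ell))$, while
\[
qDq\cong C(\R/a\Z)\rtimes\bigl(\Gamma/\langle T_a\rangle\bigr).
\]
Both corners are full.

If $\Gamma\ne\Lambda$, place the origin at the fixed point of a reflection in $\Gamma$. Then $qDq$ is the crossed product of $A_\vartheta$ by the flip, and (i) follows from Theorem~\ref{thm:rotation-facts}(iii).

If $\Gamma=\Lambda$, then $qDq\cong A_\vartheta$. Arc length defines an unnormalized finite trace on $D$, which is injective on $K_0(D)$ by Theorem~\ref{thm:rotation-facts}(i). It takes the values $na$ on $p$ and $a$ on $q$, so $[p]=n[q]$. Since $D$ is stably isomorphic to $A_\vartheta$, Theorem~\ref{thm:rotation-facts}(ii) shows that $p$ is equivalent to a direct sum of $n$ copies of $q$. Hence $pDp\cong M_n(qDq)$.
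\end{proof}

\begin{thm}\label{thm:classification}
Let $A$ be a unital simple $\Cs$-algebra with a trace $\tau$ such that $\tau(K_0(A))\cong\Z^2$ and $K_1(A)$ is not cyclic. Suppose that $A$ has a Cartan subalgebra whose spectrum contains an open arc. Then $A$ is a matrix algebra over an irrational rotation algebra.

The spectrum of each such Cartan subalgebra is a finite disjoint union of circles $X_1,\dots,X_k$. Assigning to it the multiset
\[
\{\tau(1_{X_1}),\dots,\tau(1_{X_k})\}
\]
gives a bijection from the conjugacy classes of these Cartan subalgebras onto the finite multisets of positive elements of $\tau(K_0(A))$ with sum one. In particular, $A$ has exactly one conjugacy class of Cartan subalgebras with spectrum $\T$.
\end{thm}

\begin{proof}
Let $B=C(X)$ be such a Cartan subalgebra. Since $K_1(A)$ is not cyclic, Theorem~\ref{thm:dichotomy} shows that its Weyl groupoid is $G(\Gamma;\ell)$, where $\ell_i=\tau(1_{X_i})$. The translation subgroup $\Lambda$ is a subgroup of rank at least two in $\tau(K_0(A))\cong\Z^2$, so $\Lambda\cong\Z^2$. Moreover, $1=\sum_i\ell_i$ belongs to $\Lambda$. We can therefore choose a basis $a,b$ of $\Lambda$ with $a=1/n$ for some integer $n\ge1$.

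The twist is trivial by Lemma~\ref{lem:twist}. As $K_1(A)\ne0$, Lemma~\ref{lem:algebras}(i) gives $\Gamma=\Lambda$. Lemma~\ref{lem:algebras}(ii) then gives $A\cong M_n(A_\vartheta)$ with $\vartheta=nb$. In particular, $\tau$ is the only trace on $A$, and
\[
\tau(K_0(A))=\tfrac1n(\Z+\vartheta\Z)=\Lambda.
\]
Thus $\Lambda$ does not depend on $B$, and
\begin{equation}\label{eq:normal-form}
(A,B)\cong\Bigl(\Cr(G(\Lambda;\ell)),\ \bigoplus_{i=1}^kC(\R/\ell_i\Z)\Bigr).
\end{equation}

The projections $1_{X_i}$ are the minimal projections of $B$, and every automorphism of $A$ preserves $\tau$. Hence conjugate Cartan subalgebras have the same multiset. Conversely, the right-hand side of \eqref{eq:normal-form} depends only on the multiset, so Cartan subalgebras with the same multiset are conjugate.

Finally, let $\ell'$ be any finite tuple of positive elements of $\Lambda$ with sum one. Then $\Cr(G(\Lambda;\ell'))\cong M_n(A_\vartheta)\cong A$ by Lemma~\ref{lem:algebras}(ii). The unique trace of this algebra is given by arc length, so its canonical Cartan subalgebra has multiset $\ell'$.
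\end{proof}

By Theorem~\ref{thm:rotation-facts}(i), the algebra $A_\theta$ satisfies the hypotheses of Theorem~\ref{thm:classification}. This proves Theorem~\ref{thm:A}.

\begin{cor}\label{cor:approx-inner}
The Cartan subalgebras of $A_\theta$ with spectrum $\T$, modulo approximately inner automorphisms, are in bijection with $\mathrm{GL}_2(\Z)/P$, where
\[
P=\left\{\pm\begin{pmatrix}1&n\\0&1\end{pmatrix}:n\in\Z\right\}.
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:classification}, $\Aut(A_\theta)$ acts transitively on these subalgebras. In view of Theorem~\ref{thm:rotation-facts}(iv), it suffices to show that the stabilizer of $C(\T)$ has image $P$ in $\mathrm{GL}_2(\Z)$.

Let $\Phi$ preserve $C(\T)$, and let $\epsilon$ be as in Remark~\ref{rem:isometry}. Then $\Phi(u)$ is a scalar multiple of $u^\epsilon$. The unitary $\Phi(v)v^{-\epsilon}$ commutes with $C(\T)$ and hence lies in $C(\T)$. Thus $\Phi$ sends $[u]$ to $\epsilon[u]$ and $[v]$ to an element of $\epsilon[v]+\Z[u]$, so its matrix lies in $P$. Conversely, $P$ is generated by the matrices of the flip and of the automorphism $u\mapsto u$, $v\mapsto uv$, both of which preserve $C(\T)$.
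\end{proof}

\section{Algebras with many Cartan subalgebras with circle spectrum}\label{sec:examples}

We prove Theorem~\ref{thm:E} by two constructions. In the first, the Weyl groupoid varies and the twist is trivial. In the second, the Weyl groupoid is fixed and the twist varies.

\subsection{Varying the groupoid}

Fix an irrational $\theta$. For $y\in(0,1/2)\setminus(\Z+\theta\Z)$, put $Y=\{0,y\}\subseteq\T$ and consider the orbit-breaking subalgebra
\[
A^{(y)}=\Cs\bigl(C(\T),\,vC_0(\T\setminus Y)\bigr)\subseteq A_\theta.
\]
It is simple and has finite decomposition rank \cite{TW13}. By Putnam \cite[Example~2.6]{Put98}, the inclusion fits into an exact sequence
\begin{equation}\label{eq:putnam}
0\to K_1(A^{(y)})\to K_1(A_\theta)\to\Z^Y\to K_0(A^{(y)})\to K_0(A_\theta)\to0.
\end{equation}

\begin{prop}\label{prop:orbit-breaking}
The algebras $A^{(y)}$ are mutually isomorphic and classifiable, with a unique trace and $K_1\cong\Z$. The Cartan pairs $(A^{(y)},C(\T))$ are pairwise nonisomorphic.
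\end{prop}

\begin{proof}
We have $A^{(y)}=\Cr(G_y)$, where $G_y$ is the principal groupoid generated by $\T$ and the germs of the rotation by $\theta$ at the points outside $Y$. Since the rotation has no periodic points, the set of points at which $G_y$ lacks the germ of rotation by $\theta$ is exactly $Y$. For rotation by $-\theta$, this set is $Y+\theta$.

An invariant probability measure for $G_y$ has no atoms, so it is invariant under the whole rotation and must be Lebesgue measure. By \ref{G:trace}, the only trace on $A^{(y)}$ is the restriction of the trace of $A_\theta$. By Remark~\ref{rem:isometry}, an isomorphism between the pairs for $y$ and $y'$ gives an isometry of $\T$ carrying $\{0,y\}$ onto a translate of $\{0,y'\}$. This forces $y=y'$.

The set $D_{11}(T_\theta)$ for $G_y$ is neither empty nor all of $\R$, so $G_y$ is locally finite by Proposition~\ref{prop:continuation}. Proposition~\ref{prop:locally-finite} shows that $A^{(y)}$ is nuclear and satisfies the UCT, that $K_0(A^{(y)})$ is torsion-free, and that $K_1(A^{(y)})$ is generated by $[u]$. The algebra is $\mathcal Z$-stable by \cite{Win12}, hence classifiable.

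It now follows from \eqref{eq:putnam} that $K_1(A^{(y)})\cong\Z$. The kernel of $K_0(A^{(y)})\to K_0(A_\theta)$ is a torsion-free quotient of $\Z^2$ of rank one, and so is isomorphic to $\Z$. Splitting the resulting extension, we obtain
\[
K_0(A^{(y)})\cong(\Z+\theta\Z)\oplus\Z,
\]
where $[1]$ corresponds to $(1,0)$ and the trace is the first coordinate. These data do not depend on $y$, so Theorem~\ref{thm:elliott} applies.
\end{proof}

\subsection{Varying the twist}

Let $1,\alpha,\beta$ be rationally independent. For $f\in C(\T,\R)$ with $\int f=0$, define an automorphism $\psi_f$ of $A_\alpha$ by
\[
\psi_f(g)=g(\,\cdot-\beta)\quad(g\in C(\T)),\qquad\psi_f(v)=e^{2\pi if}v.
\]
Let $E_f=A_\alpha\rtimes_{\psi_f}\Z$, with implementing unitary $w$, so that $wvw^*v^*=e^{2\pi if}$. The algebra $E_0$ is a three-dimensional noncommutative torus.

\begin{prop}\label{prop:three-torus}
The algebras $E_f$ are mutually isomorphic and classifiable, with a unique trace and $K_1\cong\Z^4$. Among the Cartan pairs $(E_f,C(\T))$ there are continuum many isomorphism classes.
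\end{prop}

\begin{proof}
Put $\Lambda=\Z+\alpha\Z+\beta\Z$. The algebra $E_f$ is a twisted crossed product of $C(\T)$ by a free action of $\Z^2$, so it is the algebra of a twist over the principal groupoid $G(\Lambda;1)$. Thus $C(\T)$ is a Cartan subalgebra, and $E_f$ is simple with a unique trace $\tau$ by \ref{G:simple} and \ref{G:trace}. As a crossed product of $A_\alpha$ by $\Z$, it is nuclear and satisfies the UCT.

By freeness, $L^\infty(\T)$ is maximal abelian in the von Neumann algebra generated by $E_f$ in the representation given by $\tau$. If $\psi_f^n$ were implemented by a unitary $z$ in the weak closure of $A_\alpha$, then $z^*w^n$ would lie in $L^\infty(\T)$. This would put $w^n$ in the weak closure of $A_\alpha$, which forces $n=0$. So the action is strongly outer. By Matui and Sato \cite{MS14}, crossed products by strongly outer actions of $\Z$ preserve $\mathcal Z$-stability for unital simple nuclear algebras with a unique trace. Since $A_\alpha$ is $\mathcal Z$-stable \cite{EE93,Win12}, the algebra $E_f$ is classifiable.

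The automorphism $\psi_f$ is homotopic to the identity, so the Pimsner--Voiculescu sequence gives $K_0(E_f)\cong K_1(E_f)\cong\Z^4$. By Pimsner's theorem \cite{Pim85} (see also \cite[Section~10.10]{Bla98}), $\tau(K_0(E_f))$ is generated by $\tau(K_0(A_\alpha))$ and the de la Harpe--Skandalis determinants of $\psi_f(u)u^*$ and $\psi_f(v)v^*$. These determinants are represented by $-\beta$ and $\int f=0$. Hence $\tau(K_0(E_f))=\Lambda$. It follows that $K_0(E_f)\cong\Lambda\oplus\Z$, with $[1]$ corresponding to $(1,0)$ and $\tau$ to the first coordinate. Theorem~\ref{thm:elliott} gives $E_f\cong E_0$.

To distinguish the pairs, choose integers $0<n_1<n_2<\cdots$ such that $n_j\alpha$ and $n_j\beta$ are both within $4^{-j}$ of an integer, and set
\[
f(x)=\sum_{j=1}^\infty2^{-j}\cos(2\pi n_jx).
\]
Let $t,t'\ge0$, and suppose that $\Phi\colon E_{tf}\to E_{t'f}$ is an isomorphism of pairs. Let $s$ and $\epsilon$ be as in Remark~\ref{rem:isometry}. Since $C(\T)$ is maximal abelian, $\Phi(v)=g_1v^\epsilon$ and $\Phi(w)=g_2w^\epsilon$ for some $g_1,g_2\in C(\T,\Uone)$. In $E_{t'f}$, the commutator $w^\epsilon v^\epsilon w^{-\epsilon}v^{-\epsilon}$ equals $e^{2\pi it'f(\,\cdot+d)}$, where $d=0$ if $\epsilon=1$ and $d=\alpha+\beta$ if $\epsilon=-1$. Applying $\Phi$ to $wvw^*v^*$ therefore gives
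\[
e^{2\pi itf(s(x))}=\frac{g_2(x)}{g_2(x-\epsilon\alpha)}\cdot\frac{g_1(x-\epsilon\beta)}{g_1(x)}\cdot e^{2\pi it'f(x+d)}.
\]
Write $g_r=u^{m_r}e^{2\pi ih_r}$ with $m_r\in\Z$ and $h_r\in C(\T,\R)$. As $\T$ is connected, there is a constant $C$ such that
\[
tf(s(x))-t'f(x+d)=h_2(x)-h_2(x-\epsilon\alpha)+h_1(x-\epsilon\beta)-h_1(x)+C.
\]
The $n_j$-th Fourier coefficient of the left-hand side has modulus at least $2^{-j-1}|t-t'|$. That of the right-hand side has modulus at most $2\pi\,4^{-j}(\|h_1\|+\|h_2\|)$. Letting $j\to\infty$, we conclude that $t=t'$.
\end{proof}

\end{document}
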